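\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz-cd,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\X}{\mathfrak X}
\newcommand{\g}{\mathfrak g}
\newcommand{\T}{\mathcal T}
\newcommand{\D}{\mathcal D}
\newcommand{\Z}{\mathcal Z}
\newcommand{\fh}{[[\hbar]]}
\newcommand{\HC}{\mathrm{HC}}
\newcommand{\Coh}{\mathrm H}
\newcommand{\Def}{\mathrm{Def}}
\newcommand{\Pois}{\mathrm{Pois}}
\newcommand{\proj}{\mathrm{proj}}
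\newcommand{\red}{\mathrm{red}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\id}{\mathrm{id}}

\title{Classification and Reduction of Star Products\\ without Homogeneity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify projectable star products without assuming linearity or
homogeneity. For arbitrary constraints, the Kontsevich class commutes with
reduction up to a correction of order $\hbar^3$. For regular constraints in any
Poisson manifold it commutes exactly, and projectable star products correspond
bijectively to projectable formal Poisson structures. In general even existence
fails: we construct a Poisson structure on $\R^{33}$, vanishing at the origin,
none of whose star products has a character there. This answers a question of
Willwacher.
\end{abstract}

\tableofcontents

\section{Introduction}

In deformation quantization \cite{BFFLS} the observables of a Poisson manifold
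$(M,\pi)$ are quantized by a star product on $C^\infty(M)\fh$. Kontsevich
\cite{Kon} proved that star products exist and that each is determined, up to
equivalence, by a class of formal Poisson structures, its \emph{Kontsevich
class}.

First class constraints single out a coisotropic submanifold $C\subseteq M$
with a projection onto a reduced phase space $B$. A star product which descends
to $B$ is called \emph{projectable}. One would like to know:
\begin{itemize}
\item Does $\pi$ have a projectable quantization?
\item What classifies these quantizations, and is the class of the reduced star
product the reduction of the class?
\end{itemize}

For symplectic manifolds we refer to Bordemann \cite{Bor} and Reichert
\cite{Rei}. Dippell, Esposito and Schnitzer \cite{DES} settled both questions
for homogeneous star products on duals of Lie algebroids with linear
constraints. For general Poisson manifolds, first order deformations are
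treated in \cite{Dip}. The construction of Cattaneo and Felder \cite{CF},
recently extended in \cite{AM}, yields a reduced star product if two Lie
algebroid cohomology groups vanish. The compatibility of quantization and
reduction is stated as an open question even for free and proper Hamiltonian
actions \cite{EKS,ENST}. On the negative side, Willwacher \cite{Wil} found a
zero of a Poisson structure at which the Kontsevich star product has no
character. He left open whether some other star product always has one.

We first remove all hypotheses from the classification of \cite{DES}.
Projectable star products are classified by projectable formal bivector fields
which solve a Maurer--Cartan equation with brackets of even arity only. The
Kontsevich class commutes with reduction up to terms that are at least cubic
(Theorem~\ref{thm:general}). Higher brackets of this kind were anticipated in
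\cite{BGHHW}. In the homogeneous case all corrections vanish for degree
reasons, and we recover the theorem of \cite{DES}.

We then show that no correction is needed if the constraints are
\emph{regular}, meaning that $\pi^\sharp$ maps the conormal bundle of $C$
isomorphically onto the tangent bundle of the fibres of $C\to B$. Projectable
star products then exist, they are classified by projectable formal Poisson
structures, and quantization commutes with reduction to all orders
(Theorem~\ref{thm:regular}). The reduced Poisson structure is arbitrary and no
cohomological condition is imposed. This covers coisotropic submanifolds of
symplectic manifolds with smooth leaf space, and free and proper Hamiltonian
reduction of all Poisson manifolds.

The statement one would hope for is the same theorem without regularity. It is
false. There is a Poisson structure on $\R^{33}$ such that, for $C=B=\{0\}$, no
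projectable star product exists at all (Theorem~\ref{thm:counter}). This
settles Willwacher's question. It also contradicts the assertion of the
preprint \cite{BGHHW} that star products adapted to a linear coisotropic
subspace of $\R^n$ of codimension at least two always exist. We have not
located the step at which that argument fails. The later paper \cite{Wil}
regards the problem as open, and none of our proofs depends on \cite{BGHHW}.

\paragraph{Organization of the paper}
Section~\ref{sec:prelim} fixes notation and lists the results on formality
that we use. The general classification is proved in
Section~\ref{sec:general}, and regular constraints are treated in
Section~\ref{sec:regular}. The counterexample occupies
Section~\ref{sec:counter}, which can be read independently of the two
preceding sections.

\section{Preliminaries}\label{sec:prelim}

\subsection{Constraint Manifolds}

Functions are complex-valued. Star products and equivalences are series of
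(bi)differential operators whose higher terms vanish on constants. We absorb
the imaginary unit into $\hbar$, so that $\star$ quantizes $\pi$ if
$[f,g]_\star=\hbar\{f,g\}+O(\hbar^2)$. We write $\X(M)$ for the multivector
fields and $(\HC(M),\partial)$ for the differential graded Lie algebra (DGLA)
of polydifferential operators vanishing on constants. The \emph{arity} is the
number of arguments, and the degree is the arity minus one.

A \emph{constraint manifold} consists of a closed submanifold
$i\colon C\hookrightarrow M$ and a surjective submersion $p\colon C\to B$. Put
\[
\mathcal J=\ker i^*,\qquad
\mathcal N=\{f\mid i^*f\in p^*C^\infty(B)\},\qquad
D=\ker Tp,\qquad \nu=TM|_C/D .
\]
Then $\mathcal N/\mathcal J=C^\infty(B)$ and $p^*TB\subseteq\nu$.

\begin{definition}[Projectability, cf.\ \cite{Bor,DES}]
A star product is \emph{projectable} if $\mathcal N\fh$ is a subalgebra and
$\mathcal J\fh$ is a left ideal which is two-sided in $\mathcal N\fh$. The
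product induced on $B$ is denoted by $\star_\red$. An equivalence is
projectable if it preserves $\mathcal N\fh$ and $\mathcal J\fh$. A multivector
field $X$ is projectable if its image $\operatorname{pr}X\in\Gamma(\Lambda\nu)$
equals $p^*X_\red$ for some $X_\red\in\X(B)$.
\end{definition}

Projectable multivector fields form a graded Lie algebra $\X_\proj$. Reduction
is a surjective morphism onto $\X(B)$, and the sequence
\begin{equation}\label{eq:ses}
0\to\X_\proj\to\X(M)\oplus\X(B)
\xrightarrow{\ \operatorname{pr}-p^*\ }\Gamma(\Lambda\nu)\to0
\end{equation}
is exact. If a Poisson structure $\pi$ is projectable, then $C$ is coisotropic
and $\pi^\sharp$ maps the conormal bundle $TC^\circ$ into $D$.

Let $\Def(M,\pi)$ be the set of equivalence classes of star products
quantizing $\pi$. Let $\Pois(M,\pi)$ be the set of formal Poisson structures
$\hbar\pi+O(\hbar^2)$ modulo flows of formal vector fields of order $\hbar$.
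The subscript $\proj$ means that both objects and equivalences are projectable.

\subsection{Formality and Kontsevich Classes}

We use the following form of the Goldman--Millson theorem \cite{DR}.
\begin{itemize}
\item[(GM)] Consider a filtered $L_\infty$-morphism between $L_\infty$-algebras
that are complete for filtrations $F^1\supseteq F^2\supseteq\cdots$ and equal
to $F^1$. If it is a quasi-isomorphism on every $F^k/F^{k+1}$, it induces a
bijection on gauge classes of Maurer--Cartan elements.
\end{itemize}
Let $\T$ and $\D$ be the analogues of $\X$ and $\HC$ for formal power series on
a vector space. Kontsevich's $L_\infty$-quasi-isomorphism $U\colon\T\to\D$ has
the following properties \cite{Kon}.
\begin{itemize}
\item[(K1)] It is $\mathrm{GL}$-equivariant, and $U_1$ is the
Hochschild--Kostant--Rosenberg (HKR) map. For $n\ge2$, $U_n$ vanishes if one
argument is a linear vector field or if all arguments are vector fields.
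\item[(K2)] The part of $U_n$ of arity $m$ is a sum over graphs without loops or
double edges, with $n$ vertices in the upper half-plane and $m$ on the real
line. The weight is the integral of a product of angle forms, one for each
edge, over a configuration space of dimension $2n+m-2$.
\item[(K3)] Reflection of the half-plane multiplies the weight by
$(-1)^{n+1+m(m-1)/2}$. Hence $U$ intertwines the involution $(-1)^{\deg}$ of
$\T$ with the involution
$\phi^\vee(f_1,\dots,f_m)=(-1)^{(m-1)(m-2)/2}\phi(f_m,\dots,f_1)$ of $\D$.
\end{itemize}

For a vector bundle $V\to X$, consider the forms $\Omega(X,\T)$ and
$\Omega(X,\D)$ with values in these algebras on the fibres of $V$. A
\emph{twist} $\Pi$ is given in each local frame by a Maurer--Cartan element,
and transforms like a connection. Its components are a fibrewise bivector field
or product, a connection, and a function-valued two-form. For $\D$ we count the
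undeformed product as part of the twist. A twist defines a differential
$d_\Pi$. By (K1), $U$ maps twists $\Pi$ to twists $U(\Pi)$ and gives an
$L_\infty$-morphism $U^\Pi$ between the twisted DGLAs. Both commute with
pull-backs in $X$. For a function-valued one-form $G$, we denote by $e^G$ the
gauge transformation that adds the inner derivation of $G$ to the connection,
and also the induced isomorphism of twisted DGLAs.

A smooth family of formal charts $T_mM\to M$ with identity derivative defines a
Taylor expansion $\tau$ and a flat connection $\mathsf D_M$. By the formal
Poincar\'e lemma, $\tau$ is a quasi-isomorphism from sections of a vector
bundle to forms with values in its jets. This applies to $\X(M)\to\Omega(M,\T)$
and $\HC(M)\to\Omega(M,\D)$. The Kontsevich class
$\kappa\colon\Def(M,\pi)\to\Pois(M,\pi)$ is the bijection for which
$\kappa(\star)=[\sigma]$ exactly when $\mathsf D_M+\tau(\star)$ and
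$U(\mathsf D_M+\tau\sigma)$ are gauge equivalent in $\hbar\Omega(M,\D)\fh$.
It does not depend on the charts \cite{Kon,Dol,BDW}.

\section{Projectable Star Products}\label{sec:general}

\subsection{The Bimodule Complex}

As in \cite{Bor,DES}, we study reduction through the bimodule $K=C^\infty(C)$.
Let $\mathfrak k$ be the space of polydifferential operators
\[
C^\infty(M)^{\otimes r}\otimes K\otimes C^\infty(B)^{\otimes s}\to K
\]
that vanish if one of the $r+s$ outer arguments is constant. Such an operator
has arity $r+s+1$. The Gerstenhaber bracket, formed from all possible
insertions, makes
\[
\mathfrak b=\HC(M)\oplus\mathfrak k\oplus\HC(B)
\]
a DGLA, cf.\ \cite{CFFR}. Maurer--Cartan elements of $\hbar\mathfrak b\fh$ are
\emph{triples} $(\star,\bullet,\star_B)$ of two star products and a bimodule
structure on $K\fh$.

\begin{lemma}\label{lem:triples}
Projectable equivalence classes of projectable star products correspond
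bijectively to gauge classes of triples, by
$\star\mapsto(\star,\,C^\infty(M)\fh/\mathcal J\fh,\,\star_\red)$.
\end{lemma}

\begin{proof}
For a triple put $I(f)=f\bullet1$ and $P(b)=1\bullet b$. These deform $i^*$ and
$p^*$ by differential operators along $i$ and $p$. By a partition of unity, such
operators factor as $i^*S$ and $Sp^*$, with $S$ a differential operator on $M$
or $C$. After a gauge transformation on $C$ and then one on $M$, we thus have
$P=p^*$ and $I=i^*$. Now $\mathcal J\fh=\ker I$ is a left ideal, and $I(g)=P(b)$
implies $I(f\star g)=I(f)\bullet b$. So $\star$ is projectable and induces the
given triple.

A projectable equivalence induces an equivalence of triples. Conversely, let
$(S_M,S_C,S_B)$ be an equivalence between the triples of two projectable star
products. Write $S_C(1)=u\bullet1$ with $u=1+O(\hbar)$. Composing with the
automorphism $(\operatorname{Ad}u^{-1},u^{-1}\bullet,\id)$ we achieve
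$S_C(1)=1$. Then $i^*S_M=S_Ci^*$ and $p^*S_B=S_Cp^*$, so $S_M$ is projectable.
\end{proof}

The next statement is a variant of the HKR theorems in \cite{BGHHW,DESW}.

\begin{proposition}[Projectable HKR Theorem]\label{prop:hkr}
The map $\Coh(\mathfrak b)\to\X(M)\oplus\X(B)$ is injective with image
$\X_\proj$. The same holds for formal power series at a point of $C$.
\end{proposition}

\begin{proof}
The differential of the ideal $\mathfrak k$ is $C^\infty(C)$-linear and does not
raise the order, so we may compute its cohomology in adapted coordinates.
Filter by the total order in the outer arguments. By the usual HKR theorem, the
first page is
\[
\Gamma\bigl(\Lambda(TM|_C\oplus p^*TB)\otimes\mathrm S\,TC\bigr).
\]
Up to signs, its differential is the Koszul differential of the injection
$(Ti,Tp)$, whose cokernel is $\nu$. Hence
$\Coh(\mathfrak k)=\Gamma(\Lambda\nu)$, represented by operators of order zero
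in $K$.

The coboundary of $(X,0,Y)$ consists of multiplication by $i^*X(f_1,\dots,f_m)$
and by $p^*Y(b_1,\dots,b_m)$. So the connecting map is
$\pm\operatorname{pr}X\pm p^*Y$. The two signs are opposite: in a chart, a
multivector field in the coordinates of $B$ acts on all three kinds of
arguments and thereby defines a cocycle of $\mathfrak b$. The claim now follows
from \eqref{eq:ses}.
\end{proof}

\begin{lemma}\label{lem:parity}
The involutions $\phi\mapsto\phi^\vee$ of $\HC(M)$ and $\HC(B)$ extend to an
involution of the DGLA $\mathfrak b$. It acts on $\Coh(\mathfrak b)$ by
$(-1)^{\deg}$.
\end{lemma}

\begin{proof}
Let $T_M,T_B$ be the tensor coalgebras on $C^\infty(M)[1]$ and
$C^\infty(B)[1]$. Then $\mathfrak b$ lies in the semidirect product of their
coderivations with the convolution algebra
$\operatorname{Hom}(T_M\otimes T_B^{\mathrm{cop}},\operatorname{Diff}(C))$.
Let $\mathsf r$ be the signed reversal of tensors, that is, the antipode for the
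shuffle product. It is an involutive anti-automorphism of the coalgebras, and
conjugation by $\mathsf r$ is $\phi\mapsto\phi^\vee$. Transposition with respect
to a positive density is an involutive anti-automorphism of
$\operatorname{Diff}(C)$. Thus $\psi\mapsto-{}^t\psi\circ\mathsf r$ is a
compatible Lie automorphism of the convolution algebra. It fixes the undeformed
bimodule structure, because multiplication operators are symmetric. The action
on cohomology is read off from Proposition~\ref{prop:hkr}.
\end{proof}

\subsection{Classification}

\begin{theorem}[General classification]\label{thm:general}
For every constraint manifold there exist
\begin{itemize}
\item an $L_\infty$-structure $(\ell_2,\ell_4,\ell_6,\dots)$ on $\X_\proj$, with
$\ell_2$ the Schouten bracket,
\item an $L_\infty$-morphism
$\iota=(\iota_1,\iota_3,\iota_5,\dots)\colon\X_\proj\to\X(M)$, with $\iota_1$
the inclusion,
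\item a bijection $\Phi$ from projectable equivalence classes of projectable
star products to gauge classes of Maurer--Cartan elements of
$\hbar\X_\proj\fh$,
\end{itemize}
such that $\Phi(\star)=[\sigma]$ implies
\[
\kappa(\star)=[\iota_*\sigma]
=\bigl[\sigma+\tfrac1{3!}\iota_3(\sigma,\sigma,\sigma)+\cdots\bigr]
\qquad\text{and}\qquad
\kappa(\star_\red)=[\sigma_\red].
\]
A projectable formal bivector field $\sigma=O(\hbar)$ is a Maurer--Cartan
element if and only if $\iota_*\sigma$ is Poisson.
\end{theorem}

\begin{proof}
Choose a contraction of $\mathfrak b$ onto its cohomology that commutes with the
involution. Homotopy transfer gives an $L_\infty$-structure $\ell$ on
$\X_\proj$ with $\ell_1=0$, and an equivariant quasi-isomorphism to
$\mathfrak b$. Lemma~\ref{lem:triples} and (GM) then give $\Phi$.

The quasi-isomorphism $U^{\mathsf D_M}\tau\colon\X(M)\to\Omega(M,\D)$ is
equivariant by (K3). As its source has zero differential, it has a left inverse.
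This inverse is built from linear splittings, so it too can be chosen
equivariant. Let $\iota$ be the composition
\[
\X_\proj\to\mathfrak b\to\HC(M)\to\Omega(M,\D)\to\X(M),
\]
and define $\iota^B\colon\X_\proj\to\X(B)$ likewise. By construction, $\iota$ and
$\iota^B$ compute $\kappa(\star)$ and $\kappa(\star_\red)$. Their linear parts
are the inclusion and the reduction.

All these maps commute with $(-1)^{\deg}$. Since $\ell_n$ has degree $2-n$ and
$\iota_n,\iota_n^B$ have degree $1-n$, the former vanishes for odd $n$ and the
latter for even $n$. Let $s$ be a linear section of the reduction map. The
coalgebra automorphism $f$ with Taylor coefficients
$\id,s\iota^B_3,s\iota^B_5,\dots$ is equivariant and satisfies
$\red\circ f=\iota^B$. Transporting everything along $f$ makes $\iota^B$ the
strict morphism $\red$.

Finally, the curvature of $\iota_*\sigma$ is the image of the curvature of
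$\sigma$ under a map $\iota_1+O(\hbar)$. This map is injective.
\end{proof}

\begin{corollary}
Every projectable Poisson structure has a projectable star product that is
associative up to and including order $\hbar^3$.
\end{corollary}

\begin{proof}
Since $\ell_3=0$, the element $\hbar\pi$ solves the Maurer--Cartan equation
modulo $\hbar^4$. Lemma~\ref{lem:triples} also holds modulo $\hbar^4$.
\end{proof}

\begin{remark}[The homogeneous case]
Theorem~\ref{thm:general} contains the classification of \cite[Section~4.2]{DES}.
On the dual of a constraint Lie algebroid, use the charts of homogeneous
connections and a density that is constant along the fibres. The cochains of a
given degree of homogeneity form a direct summand, split off by Taylor expansion
along the zero sections. So the proof applies to homogeneous cochains, and all
maps preserve homogeneity. A $k$-vector field has degree at least $-k$. Hence
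$\sigma=\hbar\pi+\hbar^2\beta^{\mathrm{ver}}$ for a projectable Lie algebroid
two-form $\beta$, and gauge transformations come from projectable one-forms.
For the same reason, $\iota_n$ for $n\ge3$ and $\ell_n$ for $n\ge4$ vanish on
these elements. What remains is the second cohomology of the complex of
projectable forms. The characteristic classes of $\star$ and $\star_\red$ are
$[\beta]$ and $[\beta_\red]$, by \cite[Section~3.3]{DES}.
\end{remark}

\section{Regular Constraints}\label{sec:regular}

Throughout this section, $\pi$ is a projectable Poisson structure which is
\emph{regular} along $C$: the map $\pi^\sharp\colon TC^\circ\to D$ is an
isomorphism. Gauge transformations by function-valued forms, which are our main
tool, also underlie the quantization of Dirac structures in \cite{Sev} and the
treatment of Morita equivalence in \cite{BDW}.

\subsection{Split Charts}

Fix formal charts on $B$, a metric on $D$, and a metric connection $\nabla$ on
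$D$. Let $(x,y,z)$ be fibre coordinates on $D\oplus D^*\oplus p^*TB$, and define
$\pi_\can$ by $\{y_a,x^b\}=\delta_a^b$. The curvature of $\nabla$ has a
Hamiltonian that is bilinear in $x$ and $y$. So there is a two-form $r$, with
values in such functions, for which $\nabla+\hbar\pi_\can+r/\hbar$ is a twist.
Put
\[
\Pi_M=\mathsf D_M+\hbar\tau\pi,\qquad
\Pi_B=\mathsf D_B+\hbar\tau\pi_\red,\qquad
\Pi'=\nabla+\hbar\pi_\can+r/\hbar+p^*\Pi_B .
\]

\begin{lemma}\label{lem:split}
One can choose the formal charts on $M$ and an identification
$TM|_C=D\oplus D^*\oplus p^*TB$ such that the following hold.
\begin{enumerate}
\item[(i)] In the charts centred on $C$ we have $C=\{y=0\}$, $p(x,0,z)=z$ and
$\tau\pi=\pi_\can+\tau\pi_\red$.
\item[(ii)] $i^*\Pi_M=e^{H/\hbar}\Pi'$ for a one-form $H$ on $C$ with values in
the ideal $(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $D\neq0$ and choose $y_1\in\mathcal J$ with nonzero differential at a
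given point of $C$. Its Hamiltonian vector field does not vanish there.
Weinstein's splitting argument \cite{Wei} gives a conjugate function $x^1$ and a
local product $M=\R^2\times M'$. The submanifold $C$ lies in $\{y_1=0\}$ and is
invariant under $\partial_{x^1}$. Hence $C=\R\times C'$, with $C'\subseteq M'$
again regular. By induction we get local coordinates as in (i). Translating in
$x$ and using the charts of $B$, we obtain local families of formal charts that
satisfy (i) and whose derivative is the identity on $D$.

Two such families differ by a formal Poisson automorphism $\psi$. It preserves
$\{y=0\}$, commutes there with the projection to $z$, and has derivative the
identity on $D$. Its linear part is unipotent, being the identity on $D$, on
$TC/D$ and on $TM/TC\cong D^*$. So the powers $\psi^s$ are defined, are
polynomial in $s$ in each order, and have the same properties. Taking cut-off
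functions for $s$, we glue the local families to one over $C$. Its derivative
gives the identification of $TM|_C$. It extends to $M$, because charts with a
given derivative form a tower of affine bundles.

The difference of the connections in $i^*\Pi_M$ and $\Pi'$ takes values in
Poisson vector fields $Y$ that are tangent to $\{y=0\}$ and satisfy
$Yz\in(y)$. By the Poincar\'e lemma in $(x,y)$, there is a function $H$ vanishing
at $x=y=0$ such that $Y$ and $\{H,\cdot\}$ agree on $x$ and $y$. This determines
$H$ uniquely, and tangency gives $H\in(y)$. The functions $Yz-\{H,z\}$ commute
with $x$ and $y$ and lie in $(y)$, so they vanish. Now $i^*\Pi_M$ and
$e^{H/\hbar}\Pi'$ have the same bivector field and the same connection. Their
two-forms therefore differ by a Casimir function in $(y)$, which is zero.
\end{proof}

Let $\star_W$ be the Weyl--Moyal product in $(x,y)$. For an operator $\phi$ in
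the variables $z$, and functions $w_k$ of $(x,y)$ and $a_k$ of $z$, set
\begin{equation}\label{eq:j}
(j\phi)(w_1a_1,\dots,w_ma_m)
=(w_1\star_W\cdots\star_Ww_m)\,\phi(a_1,\dots,a_m).
\end{equation}
This map respects insertions. On multivector fields in $z$, let $j$ be the
inclusion.

\begin{lemma}\label{lem:product}
\begin{enumerate}
\item[(i)] $U(\Pi')=\nabla+r/\hbar+jp^*U(\Pi_B)$ and
$U^{\Pi'}\circ j=j\circ U^{p^*\Pi_B}$.
\item[(ii)] Let $\Pi$ be a twist with bivector field $\hbar\varpi$ and let $G$ be
a function-valued one-form. Then $U(e^{G/\hbar}\Pi)=e^{\hat G/\hbar}U(\Pi)$,
where
\[
\hat G=\sum_{n\ge0}\frac{\hbar^n}{n!}U_{n+1}(\varpi,\dots,\varpi,G)
=G+O(\hbar^2).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Work in a local frame. By (K1), the connection form of $\nabla$ contributes
only through $U_1$. Consider a graph with $k$ vertices $\hbar\pi_\can$, with $l$
vertices $r/\hbar$, and with $n$ vertices carrying multivector fields in $z$.
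Its operator vanishes if an edge joins the last $n$ vertices to the first $k+l$.

Let $n\ge1$, and use the affine group to fix one of the last $n$ vertices. Only
$2k$ angle forms depend on the $2(k+l)$ coordinates of the first vertices, so the
weight vanishes unless $l=0$. Each vertex $\pi_\can$ is then joined to two
vertices on the real line. Integrating it out gives the same factor as in
$\star_W$, whatever the positions of the other vertices. The sum over $k$ is
therefore $jU_n$.

If $n=0$, then $2k=2k+2l+m-2$. The case $l=0$, $m=2$ gives $\star_W$. In the case
$l=1$, $m=0$ we have $k=0$, since there are no double edges. This gives
$r/\hbar$.

(ii) The path $\Pi_s=e^{sG/\hbar}\Pi$ is the gauge flow generated by $G/\hbar$.
Hence $U(\Pi_s)$ is the gauge flow generated by $U_1^{\Pi_s}(G)/\hbar$. This
element has total degree zero and form degree at least one, so it is a
function-valued one-form. Only the zero-form part $\hbar\varpi$ of $\Pi_s$ can
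contribute to it, and thus it equals $\hat G/\hbar$. Finally
$U_2(\varpi,G)=0$, since its graph would have a double edge.
\end{proof}

\subsection{Existence}

Let $\mathcal B$ be the bundle over $C$ of formal versions of $\mathfrak b$,
built from $\C[[x,y,z]]$, $\C[[x,z]]$ and $\C[[z]]$. Using the metric on $D$,
identify $K$ with the half-densities along the fibres of $p$, and expand these
in the frame $|dx|^{1/2}$. Define
\[
\mathfrak r=\bigl\{(a,\beta,b)\in
\Omega(M,\D)\times\Omega(C,\mathcal B)\times\Omega(B,\D)
\bigm|\beta\text{ has outer components }i^*a,\ p^*b\bigr\}.
\]
Taylor expansion $\tau\colon\mathfrak b\to\mathfrak r$ is a morphism of DGLAs. It
is a quasi-isomorphism, by the formal Poincar\'e lemma on the ideal
$\mathfrak k$ and on the quotient.

The Weyl algebra acts on $\C[[x]]\fh$ by $y_a\mapsto\hbar\partial_{x^a}$ in Weyl
ordering. Formula \eqref{eq:j} thus also makes sense if one $w_k$ lies in this
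module and the later ones are absent. This extends $j$ to a map $\hat\jmath$
into $\mathcal B$, which respects insertions and has outer components $j\phi$
and $\phi$. As $\nabla$ is metric, $r$ is traceless, so $r/\hbar$ acts on the
module as a linear vector field. Hence $\nabla+r/\hbar+\hat\jmath p^*U(\Pi_B)$ is
a twist for $\mathcal B$. Regard $\hat H$ as a form with values in the first
algebra and put
\[
\Xi=e^{\hat H/\hbar}\bigl(\nabla+r/\hbar+\hat\jmath p^*U(\Pi_B)\bigr).
\]

\begin{proposition}[Existence]\label{prop:exist}
There are a triple $\xi_0$ and a gauge transformation $g$ of
$\hbar\mathfrak r\fh$ with
\[
g\tau\xi_0=\bigl(U(\Pi_M),\,\Xi,\,U(\Pi_B)\bigr).
\]
In particular, there is a projectable star product with
$\kappa(\star)=[\hbar\pi]$ and $\kappa(\star_\red)=[\hbar\pi_\red]$.
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:split} and~\ref{lem:product}, the outer components of $\Xi$
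are $i^*U(\Pi_M)$ and $p^*U(\Pi_B)$. Its two module structures are the undeformed
ones modulo $\hbar$. Since $\hat H=H+O(\hbar^2)$ and $H\in(y)$, its connection on
$\C[[x,z]]\fh$ is
\[
\nabla+p^*\mathsf D_B+
\Bigl(\frac{\partial H}{\partial y_a}\frac{\partial}{\partial x^a}
+\frac12\frac{\partial^2H}{\partial x^a\partial y_a}\Bigr)\Big|_{y=0}+O(\hbar).
\]
The bracket is the Lie derivative of half-densities along $\{H,\cdot\}|_{y=0}$.
By Lemma~\ref{lem:split}(ii), the term of order zero is therefore the flat
connection on the jets of $K$. So $(U(\Pi_M),\Xi,U(\Pi_B))$ defines a
Maurer--Cartan element of $\hbar\mathfrak r\fh$. Now apply (GM) to $\tau$, and
then Lemma~\ref{lem:triples}.
\end{proof}

\subsection{Classification}

Because $H/\hbar$ is not small in $\hbar$, we replace the $\hbar$-adic
filtration by a d\'ecalage in the sense of Deligne \cite{Del}. Consider one of
our DGLAs over $\C((\hbar))$, with a twisted differential $d$. Let $L^k$ consist
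of the elements whose part of arity $m$ is divisible by $\hbar^{k+m-1}$, for
every $m$. Then
\begin{equation}\label{eq:L}
[L^k,L^l]\subseteq L^{k+l},\qquad
U_n(L^{k_1},\dots,L^{k_n})\subseteq L^{k_1+\dots+k_n+n-1}.
\end{equation}
For all twists considered here, $\partial L^k\subseteq L^{k-1}$ and $d-\partial$
preserves $L^k$. For multivector fields, $\partial=0$. The subspaces
\[
F^k=\{a\in L^k\mid da\in L^k\}
\]
satisfy $L^{k+1}\subseteq F^k\subseteq L^k$, and they make $F^1$ a complete
filtered DGLA. We call the $\partial$-cohomology of the leading coefficients,
with the differential induced by $d$, the \emph{symbol complex}.

\begin{lemma}\label{lem:symbol}
The natural map from $F^k/F^{k+1}$ to the symbol complex is a
quasi-isomorphism.
\end{lemma}

\begin{proof}
It is surjective with kernel $(L^{k+1}+dL^{k+1})/F^{k+1}$. If $a+db$ is a cocycle
in this kernel, with $a,b\in L^{k+1}$, then $da\in L^{k+1}$. So $a\in F^{k+1}$,
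and the cocycle is the coboundary of $b$.
\end{proof}

\begin{theorem}[Quantization commutes with reduction]\label{thm:regular}
Let $\pi$ be projectable and regular along $C$. Then there is a bijection
$\Phi_\proj$ that makes the following diagram commute:
\[
\begin{tikzcd}
\Def(M,\pi)\arrow[r,"\kappa"] & \Pois(M,\pi)\\
\Def_\proj(M,\pi)\arrow[u]\arrow[d,"\red"']\arrow[r,"\Phi_\proj"]
 & \Pois_\proj(M,\pi)\arrow[u]\arrow[d,"\red"]\\
\Def(B,\pi_\red)\arrow[r,"\kappa"] & \Pois(B,\pi_\red).
\end{tikzcd}
\]
\end{theorem}

\begin{proof}
We construct a chain of filtered $L_\infty$-morphisms
\begin{equation}\label{eq:chain}
\X_\proj\xrightarrow{\ \tau\ }\mathfrak h_c\xleftarrow{\ e\ }\mathfrak s_c
\xrightarrow{\ U\ }\mathfrak s_q\xrightarrow{\ e\ }\mathfrak h_q
\xleftarrow{\ g\tau\ }\mathfrak b
\end{equation}
over $\C((\hbar))$, where the two ends are twisted by $\hbar\pi$ and $\xi_0$.

\emph{The algebras.} Elements of the four middle terms have components $a$ on
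$M$, $b$ on $B$ and $\gamma$ on $C\times[0,1]$, subject to $\gamma|_{t=0}=i^*a$.
These are forms with values in $\T$ for the subscript $c$, and in $\D$ for the
subscript $q$. The fibres for $\gamma$ are those of $TM|_C$. The components $a$
and $b$ are twisted by $\Pi_M$ and $\Pi_B$, or by their images under $U$.
\begin{itemize}
\item In $\mathfrak s_c$ and $\mathfrak s_q$ we require $\gamma|_{t=1}=jp^*b$. We
twist $\gamma$ by $e^{(1-t)H/\hbar}\Pi'$, or by its image under $U$.
\item In $\mathfrak h_c$ we require $\gamma|_{t=1}$ to be fibrewise projectable
with reduction $p^*b$. We twist $\gamma$ by $i^*\Pi_M$.
\item In $\mathfrak h_q$ there is a further component
$\beta\in\Omega(C,\mathcal B)$, with outer components $\gamma|_{t=1}$ and $p^*b$.
We twist $\gamma$ by $i^*U(\Pi_M)$ and $\beta$ by $\Xi$.
\end{itemize}

\emph{The maps.} The two outer maps use paths $\gamma$ that are constant in $t$.
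The middle map is the twisted Kontsevich morphism on each component. It
respects the condition at $t=1$ by Lemma~\ref{lem:product}(i), and it is
filtered by \eqref{eq:L}. The maps $e$ fix $a$ and $b$. They apply
$e^{tH/\hbar}$, respectively $e^{t\hat H/\hbar}$, to $\gamma$, and in the quantum
case they set $\beta=e^{\hat H/\hbar}\hat\jmath p^*b$. The twists match by
Lemmas~\ref{lem:split}(ii) and~\ref{lem:product}(ii). The condition at $t=1$ in
$\mathfrak h_c$ holds because $H\in(y)$ is projectable with reduction zero.
These maps are filtered, since $H/\hbar$ and $\hat H/\hbar$ lie in $L^0$ and
$\log g$ lies in $L^1$.

\emph{The symbols.} Linear interpolation in $t$ commutes with $\partial$ and
splits off the paths that vanish at both ends. By the HKR theorem and
Proposition~\ref{prop:hkr}, the symbol complexes of $\mathfrak s_q$,
$\mathfrak h_q$ and $\mathfrak b$ are therefore $\mathfrak s_c$, $\mathfrak h_c$
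and $\X_\proj$, with $\hbar$ set to $1$. On symbols, $U$ and $g$ act as the
identity by \eqref{eq:L}, and the last two arrows of \eqref{eq:chain} coincide
with the first two. It remains to show that these two are quasi-isomorphisms.

For $\tau$, filter by arity, which removes $[\pi,\cdot]$ from the differential.
The complex of all $(a,\gamma,b)$ with $\gamma|_{t=0}=i^*a$ is then a resolution
of $\X(M)\oplus\X(B)$. Its quotient by $\mathfrak h_c$ is the complex of forms on
$C$ with values in the jets of $\Lambda\nu$, which resolves $\Gamma(\Lambda\nu)$.
Comparison with \eqref{eq:ses} shows that $\tau$ is a quasi-isomorphism.

The map $e$ is injective. The assignment
$(a,\gamma,b)\mapsto\gamma|_{t=1}-e^Hjp^*b$ identifies its cokernel with
$\Omega(C,\T_0)$, where $\T_0$ is the ideal of $\T$ generated by the $y_a$ and
$\partial_{x^a}$. Filter by form degree, so that only $[\tau\pi,\cdot]$ remains.
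This derivation maps $y_a$ to $\pm\partial_{x^a}$. Let $h$ be the odd derivation
that maps this element back to $y_a$ and kills the other generators. Its
commutator with $[\tau\pi,\cdot]$ counts the factors $y_a$ and $\partial_{x^a}$,
so it is invertible on $\T_0$. Hence the cokernel is acyclic.

\emph{The bijection.} By Lemma~\ref{lem:symbol} and (GM), all arrows of
\eqref{eq:chain} induce bijections on gauge classes of Maurer--Cartan elements
in $F^1$. On the left we obtain $\Pois_\proj(M,\pi)$. On the right we obtain the
triples that agree with $\xi_0$ to first order, modulo the gauge transformations
that preserve the first order. By Proposition~\ref{prop:hkr}, every triple
quantizing $\pi$ is equivalent to such a triple. So Lemma~\ref{lem:triples}
identifies the right-hand side with $\Def_\proj(M,\pi)$. This defines
$\Phi_\proj$.

\emph{The diagram.} Passing to the components on $M$ maps \eqref{eq:chain} to
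\[
F^1\X(M)\xrightarrow{\ U\tau\ }F^1\Omega(M,\D)\xleftarrow{\ g\tau\ }F^1\HC(M),
\]
where both arrows again induce bijections. We check that the resulting bijection
is $\kappa$. Let $\star$ agree with the star product of $\xi_0$ to first order,
and let $\kappa(\star)=[\sigma]$. Then $g(\mathsf D_M+\tau(\star))$ and
$U(\mathsf D_M+\tau\sigma)$ are related by a gauge transformation
$\exp(\hbar\eta_1+\cdots)$. Both equal $U(\Pi_M)$ modulo $\hbar^2$, so $\eta_1$
is closed. In particular its part of arity one is $\partial$-closed, and the
gauge transformation comes from $F^1$. This proves that the upper square
commutes. The components on $B$ give the lower square in the same way.
\end{proof}

\begin{example}[Hamiltonian reduction]
Let $G$ act on a Poisson manifold with an equivariant momentum map $\mu$, and
suppose the action is free and proper on $C=\mu^{-1}(0)$. The $d\mu^X$ span
$TC^\circ$ and are mapped to the fundamental vector fields, so $\pi$ is regular
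along $C$. Thus the Kontsevich star product of $M$ is equivalent to a
projectable one whose reduction is equivalent to the Kontsevich star product of
$C/G$. The same holds for every projectable formal deformation of $\pi$.
\end{example}

\section{A Poisson Structure without Projectable Quantization}\label{sec:counter}

The example rests on the fact that the quadratic Casimir element of
$\mathfrak{sp}_4$ takes different values in the trivial and in the Weil
representation. We use this to build a zero and a nearby symplectic leaf which
cannot both be quantized. We then give the leaf a monodromy which forces it to
be quantized. The last step is an analogue of the stability of symplectic leaves
studied by Crainic and Fernandes \cite{CrF}.

\subsection{Transversal Algebras and their Characters}

Let $R$ be a commutative $\C$-algebra. A \emph{deformation} of $R[[y]]$ is an
$\hbar$-adically complete $R\fh$-algebra $\Z$ without $\hbar$-torsion such that
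$\Z/\hbar\Z=R[[y]]$. A \emph{character} is an $R\fh$-algebra homomorphism
$\Z\to R\fh$. We write $[a,b]_\hbar=\hbar^{-1}[a,b]$.

Assume that the induced Poisson structure is defined over $\C$ and vanishes at
$y=0$, and that its isotropy Lie algebra $\mathfrak l=(y)/(y)^2$ is perfect. Let
$I\subseteq\Z$ be the ideal generated by all $[a,b]_\hbar$. Every character
annihilates $I$. By Nakayama's lemma the image of $I$ in $R[[y]]$ is $(y)$, so we
can choose lifts $\hat y_i\in I$. Successive approximation in $\hbar$ gives
\begin{equation}\label{eq:Z}
\Z=R\fh+\sum\nolimits_i\Z\hat y_i .
\end{equation}

\begin{lemma}\label{lem:character}
Let $R=\C$. If $\Z$ has an automorphism whose classical limit fixes no nonzero
class in $\Coh^2(\mathfrak l,\C)$, then $\Z$ has a character.
\end{lemma}

\begin{proof}
If $I\cap\C\fh=0$, then $\Z/I=\C\fh$ by \eqref{eq:Z}. Otherwise
$I\cap\C\fh=(\hbar^m)$ with $m\ge1$. The space $\mathfrak e=I/(I^2+\hbar I)$ is a
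Lie algebra under $[\cdot,\cdot]_\hbar$. It is spanned by the $\hat y_i$ and the
central element $\hbar^m$. It is perfect, because $I$ is generated by brackets
of its own elements and $\Z$ acts on $\mathfrak e$ by scalars.

We claim that $\hbar^m\neq0$ in $\mathfrak e$. If not, then
$\hbar^m=\sum b_i\hat y_i$ in the commutative ring $\Z/\hbar I$. Modulo $\hbar$
this is a relation among the $y_i$. Hence
$b_i=\sum c_{ij}\hat y_j+\hbar b_i'$ with $c_{ij}=-c_{ji}$, and the sum
$\sum b_i\hat y_i$ vanishes in $\Z/\hbar I$. Thus $\hbar^{m-1}\in I$, which is
false.

So $\mathfrak e$ is a perfect central extension of $\mathfrak l$ by $\C\hbar^m$.
Its class is nonzero and is fixed by every automorphism of $\Z$, contrary to the
hypothesis.
\end{proof}

Now let $\mathcal A=R[[w,y]]\fh$ carry a star product whose Poisson structure is
the sum of a constant symplectic structure $\omega$ in $w$ and the above
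structure in $y$. Call $\mathcal A$ \emph{good} if it has a homomorphism to a
deformation of $R[[w]]$ that lifts the restriction to $y=0$. The following
splitting is standard, cf.\ \cite{Los}.

\begin{lemma}\label{lem:centralizer}
The $w_a$ have lifts with $[\hat w_a,\hat w_b]_\hbar=\omega_{ab}$, unique up to
inner automorphisms. Their centralizer $\Z$ is a deformation of $R[[y]]$. It has
a character if and only if $\mathcal A$ is good. In that case the restriction
lifts to a homomorphism $\rho$ into the Weyl--Moyal algebra $R[[w]]\fh$, and each
coefficient of $\rho(f)$ is a finite $R$-linear combination of coefficients of
$f$.
\end{lemma}

\begin{proof}
Argue order by order in $\hbar$. By the Jacobi identity, the error in the
commutation relations is a closed two-form in $w$. The difference of two systems
of lifts is a closed one-form, and so is the obstruction to lifting an element
of $R[[y]]$ to $\Z$. The Poincar\'e lemma proves the first two claims.

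The product is bidifferential in each order, so the topology defined by powers of
the ideal $(w,y,\hbar)$ is that of coefficientwise convergence. Every element is
uniquely a convergent sum $\sum z_\alpha\hat w^\alpha$ with $z_\alpha\in\Z$.
Applying a character to the $z_\alpha$ defines $\rho$. This map is $R$-linear
and respects the ideals generated by the coordinates and $\hbar$. It is
therefore continuous, which is the claim about coefficients. Conversely, a
homomorphism as in the definition maps $\Z$ to the centralizer of the images of
the $\hat w_a$, and this centralizer is $R\fh$.
\end{proof}

\subsection{The Poisson Structure}

Let $\g=\mathfrak{sp}_4(\R)$ be the Poisson algebra of quadratic forms in the
standard Darboux coordinates $u_1,\dots,u_4$, with $u_1,u_2$ conjugate. Write
$\omega_{ab}=\{u_a,u_b\}$, and let $\xi_{ab}\in\g$ be the form $u_au_b$. The
invariant polynomials on $\g^*$ are freely generated by
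\[
\Psi=\sum\omega_{ac}\omega_{bd}\,\xi_{ab}\xi_{cd}
\]
and a quartic $\Psi_4$. The momentum map $\mu\colon\R^4\setminus\{0\}\to\g^*$
covers a minimal nilpotent orbit. Put $u^0=(1,0,0,0)$ and $e=\mu(u^0)$. The
stabilizer $\g_e=\mathfrak{sl}_2\ltimes\mathfrak{heis}_3$ is perfect, and its
centre is spanned by $d_e\Psi\ne0$.

By \cite{Wei}, a neighbourhood of $e$ is a product $V\times S$. Here $V$ is a
neighbourhood of $u^0$ in $\R^4$, and $S$ is a Poisson manifold with a zero $e$
of isotropy $\g_e$. The Casimir function $\Psi$ is a function on $S$, which we
complete to coordinates $(s,\Psi)$ centred at $e$. Then
\[
P=\{(\xi,\eta)\in\g^*\times S\mid\Psi(\xi)=\Psi(\eta)\}
\]
is a Poisson manifold of dimension $15$, with coordinates $(\xi,s)$ and a zero
$o=(0,e)$. The points $(\epsilon^2e,e)$ with $\epsilon>0$ lie on one symplectic
leaf. Near $(e,e)$ we have $P=V\times T$, where
\[
T=\{(\eta,\eta')\in S\times S\mid\Psi(\eta)=\Psi(\eta')\}.
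\]
Exchanging $\eta$ and $\eta'$ is a Poisson automorphism $\theta$ of $T$. The
isotropy algebra of $T$ at $(e,e)$ is the perfect Lie algebra
\[
\mathfrak l_0=(\g_e\oplus\g_e)/\R(d_e\Psi,-d_e\Psi)
=(\mathfrak{sl}_2\oplus\mathfrak{sl}_2)\ltimes\mathfrak{heis}_5 .
\]
By the Hochschild--Serre theorem, $\Coh^2(\mathfrak l_0)$ is computed by the
cochains on $\mathfrak{heis}_5$ that are invariant under
$\mathfrak{sl}_2\oplus\mathfrak{sl}_2$. The invariant two-cochains are spanned by
the area forms of the two standard representations, and their sum is exact. So
\begin{equation}\label{eq:sign}
\theta\text{ acts on }\Coh^2(\mathfrak l_0)\text{ by }-1 .
\end{equation}

\emph{Attaching a loop.} Choose a closed cube $Q\subseteq V$ centred at $u^0$ of
side $2\delta$, and a relatively compact $\theta$-invariant open neighbourhood
$T'$ of $(e,e)$ in $T$. Remove the plane $(u_1,u_2)=(1+\delta/2,0)$ from the
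interior $Q^\circ$. Over the complement, let $E$ be the flat bundle with fibre
$T'$ and monodromy $\theta$. Remove the compact set
$(Q\cap\{u_1=1\})\times\overline{T'}$ from $P$, and glue in $E$ along
$(Q^\circ\cap\{u_1<1\})\times T'$. The result is a Poisson manifold. It is
Hausdorff, because a sequence in the overlap that converges in $E$ to a point
outside the overlap converges in $P$ to a removed point.

Consider the segment $\{(\epsilon^2e,e)\mid0\le\epsilon<1\}$. Prolong it along
the $u_1$-axis in $E$ until it meets the circle of radius $\delta/4$ around the
puncture in the $(u_1,u_2)$-plane. The segment and the circle form a lasso, all
of whose points except $o$ lie on one leaf. Let $M_0$ be an open neighbourhood
that deformation retracts onto the lasso.

\emph{Extending to $\R^{33}$.} Embed $M_0$ as a closed submanifold of $\R^{33}$.
As $M_0$ is homotopy equivalent to a circle, its normal bundle is determined by
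its rank $18$ and its orientability. So it is isomorphic to a flat bundle with
fibre $\mathfrak c^*$, where $\mathfrak c=\mathfrak{so}_3^{\oplus6}$, and with
monodromy either the identity or the exchange of two summands. The total space
has a Poisson structure that is locally the product $M_0\times\mathfrak c^*$. The
squared norm $|k|^2$ of $k\in\mathfrak c^*$ is a global Casimir function. Identify
the total space with a tubular neighbourhood whose unit disc bundle is closed in
$\R^{33}$. Multiply the Poisson structure by a function of $|k|^2$ that equals
$1$ near $0$ and vanishes for $|k|\ge\frac12$, and extend by zero. This defines
a Poisson structure $\pi$ on $\R^{33}$. We place $o$ at the origin.

\subsection{Non-existence}

\begin{theorem}\label{thm:counter}
The Poisson structure $\pi$ on $\R^{33}$ vanishes at the origin. No star product
quantizing $\pi$ has a character of the form
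$\chi=\mathrm{ev}_0+\sum_{r\ge1}\hbar^r\chi_r$, with $\chi_r$ differential
operators evaluated at $0$. In particular, for $C=B=\{0\}$ there is no
projectable star product quantizing $\pi$.
\end{theorem}

\begin{proof}
Let $\star$ quantize $\pi$. For a point $m$, let $\mathcal A_m$ be the algebra of
Taylor series at $m$ with the induced product. At the points $m\ne o$ of the
lasso, the transversal Poisson structure is $T\times\mathfrak c^*$. Its isotropy
algebra $\mathfrak l_0\oplus\mathfrak c$ is perfect, and its second cohomology is
$\Coh^2(\mathfrak l_0)$.

\emph{Step 1: $\mathcal A_m$ is good for all $m\ne o$ on the lasso.} Let $h$ be a
real function of compact support, with Hamiltonian flow $\varphi_t$. By variation
of constants, the derivation $[h,\cdot]_\hbar$ integrates to automorphisms
$\varphi_t^*\circ(\id+O(\hbar))$ of $\star$, whose corrections are differential
operators. These induce isomorphisms
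$\mathcal A_{\varphi_t(m)}\cong\mathcal A_m$. Goodness is therefore constant along
the leaf, and we may take $m$ on the circle.

Near the circle let $h$ be half the squared distance from the puncture in the
$(u_1,u_2)$-plane. Near $m$, the map $\varphi_{2\pi}$ is the identity in $u$ and
the monodromy on $T\times\mathfrak c^*$. Its lift is an automorphism of
$\mathcal A_m$. By Lemma~\ref{lem:centralizer} we can correct it by an inner
automorphism so that it fixes the $\hat w_a$. It then restricts to $\Z$. By
\eqref{eq:sign} and Lemma~\ref{lem:character}, $\Z$ has a character.

\emph{Step 2: passing to $o$.} Let $R$ be the algebra of functions
$\epsilon^{-n}f(\epsilon)$ on $(0,1)$ with $f\in C^\infty([0,1))$. Taylor
expansion at $\epsilon=0$ maps $R$ to $\K=\C((\epsilon))$. The matrices
$g_\epsilon=\operatorname{diag}(\epsilon,\epsilon^{-1},1,1)$ act on
$P\times\mathfrak c^*$ by Poisson maps. They fix $s$ and $k$, and act linearly on
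$\xi$ with entries in $\R[\epsilon^{\pm1}]$. They move $m_1=(e,e,0)$ along the
segment, to $(\epsilon^2e,e,0)$.

Pull back functions and the coefficients of $\star$ by $g_\epsilon$, and expand at
$m_1$ in split coordinates $(w,y)$, where $w=u-u^0$. All coefficients lie in $R$.
We obtain a star product on $\mathcal A_R=R[[w,y]]\fh$, whose Poisson structure is
independent of $\epsilon$, and a homomorphism
$C^\infty(\R^{33})\fh\to\mathcal A_R$. Evaluation at $\epsilon$ maps
$\mathcal A_R$ to $\mathcal A_{g_\epsilon m_1}$.

Choose lifts $\hat w_a$ over $R$, with centralizer $\Z_R$. By Step~1, each
evaluated centralizer has a character. Together these give a homomorphism
$\Z_R\to\prod_\epsilon\C\fh$. It annihilates $I$, so by \eqref{eq:Z} its image is
$R\fh$. Lemma~\ref{lem:centralizer} now gives a homomorphism
$\mathcal A_R\to R[[w]]\fh$.

A function that is flat at $o$ yields coefficients that are flat at $\epsilon=0$.
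By the last part of Lemma~\ref{lem:centralizer}, the same is true of its image.
Hence we obtain a homomorphism
\[
\rho\colon\mathcal A_o=\C[[\xi,s,k]]\fh\longrightarrow\mathcal W=\K[[w]]\fh
\]
into the Weyl--Moyal algebra. Its classical limit $\rho_0$ sends $s$ and $k$ to
$0$, and $\xi_{ab}$ to $v_av_b$. Here $v=g_\epsilon(u^0+w)$ is another system of
affine Darboux coordinates.

\emph{Step 3: comparing Casimir elements.} The $\g$-module $\C[[\xi,s,k]]$ is a
product of finite-dimensional modules. By Whitehead's lemmas, the inclusion of
$\g$ lifts to a Lie algebra homomorphism
$J\colon\g\to(\mathcal A_o,[\cdot,\cdot]_\hbar)$. By the same lemmas, the
centralizer $\mathcal C$ of $J(\g)$ is a deformation of the algebra of invariants
\[
\C[[\Psi,\Psi_4,s,k]].
\]
This is the algebra of formal functions on $S\times\mathfrak c^*\times\R$, with
$\Psi_4$ as last coordinate. Its isotropy algebra is
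$\g_e\oplus\mathfrak c\oplus\R\Psi_4$. Let $\hat\Psi,\hat\Psi_4\in\mathcal C$ be
the symmetrizations of $\Psi$ and $\Psi_4$ in the elements $J(\xi_{ab})$.

Both $\rho J$ and $\rho_0|_\g$ are Lie algebra homomorphisms into $\mathcal W$,
and they have the same classical limit. The action of $\g$ on the formal
neighbourhood of $w=0$ is transitive with perfect stabilizer. So
$\Coh^1(\g,\K[[w]])=0$ by Shapiro's lemma. After composing $\rho$ with an inner
automorphism we may therefore assume $\rho J(\xi_{ab})=v_av_b$. Transitivity also
gives $\rho(\mathcal C)\subseteq\K\fh$. In
$\sum\omega_{ac}\omega_{bd}\,(v_av_b)\star_W(v_cv_d)$ the terms of order $0$ and
$1$ cancel, and we find
\[
\rho(\hat\Psi)=\frac{\hbar^2}{4}\sum\omega_{ac}\omega_{bd}
(\omega_{ac}\omega_{bd}+\omega_{ad}\omega_{bc})
=\frac{\hbar^2}{4}(16+4)=5\hbar^2 .
\]
The scalar $\rho(\hat\Psi_4)$ is homogeneous of degree $8$ when $v$ has degree $1$
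and $\hbar$ has degree $2$. So it is a multiple of $\hbar^4$.

Suppose now that $\chi$ exists. It is a character of $\mathcal A_o$. It
annihilates $J(\g)$, as $\g$ is perfect, and so
$\chi(\hat\Psi)=\chi(\hat\Psi_4)=0$. Thus $\rho$ and $\chi$ are two homomorphisms
$\mathcal C\to\K\fh$. Both deform the evaluation at the origin, and they differ
on $\hat\Psi$ by $5\hbar^2$. Write
\[
\rho-\chi=\hbar^n\lambda+O(\hbar^{n+1}),\qquad\lambda\ne0,\quad1\le n\le2 .
\]
Then $\lambda\colon\C[[\Psi,\Psi_4,s,k]]\to\K$ is a derivation at the origin. It
annihilates Poisson brackets, because $\rho$ and $\chi$ annihilate
$[\mathcal C,\mathcal C]_\hbar$. Hence it vanishes on the perfect Lie algebra
$\g_e\oplus\mathfrak c$. It also vanishes on $\Psi_4$, since
$(\rho-\chi)(\hat\Psi_4)=O(\hbar^4)$. So $\lambda=0$, a contradiction.

Finally, a projectable star product for $C=B=\{0\}$ would have $\mathrm{ev}_0$ as
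a character.
\end{proof}

\begin{remark}
Theorem~\ref{thm:counter} covers the Kontsevich star products of all formal
Poisson structures extending $\pi$, whatever the values of their higher terms at
the origin. This is the case left open in \cite{Wil}. It also shows that the
higher brackets in Theorem~\ref{thm:general} cannot be removed in general, since
otherwise $\hbar\pi$ would be a Maurer--Cartan element. In other words,
$\mathfrak b$ is not formal for $\{0\}\subseteq\R^{33}$. The obstruction uses a
loop at a finite distance from the origin. We do not know whether the formal germ
of a Poisson structure at a zero can be obstructed in the same sense.
\end{remark}

\end{document}
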